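\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Un}{U}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Anosov subgroups of maximal dimension and holomorphicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a $P_1$-Anosov subgroup of $\Un(p,q)$, $p>q$, of the largest possible cohomological dimension acts cocompactly on a contractible complex submanifold of projective space. Such a subgroup of $\Sp(p,q)$ is a lattice in $\Sp(p,1)\times\Sp(q-1)$. As a consequence, Tholozan's geometric fibration conjecture holds for $\SU(2n,2)/\Sp(n,1)$, $n\geq 2$, and the base of the fibration is a projective variety.
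\end{abstract}

\maketitle

\section{Introduction}

Let $\F$ be $\C$ or $\HH$, let $d=\dim_\R\F$, and let $G$ be the isometry group of a Hermitian space $V=\F^{p,q}$, $p\geq q\geq 1$. Thus $G$ is $\Un(p,q)$ or $\Sp(p,q)$. A finitely generated subgroup $\Gamma\subset G$ is called \emph{$P_1$-Anosov} if the ratio of the two largest singular values of $\gamma\in\Gamma$ grows exponentially with the word length of $\gamma$. The virtual cohomological dimension of such a group satisfies
\begin{equation}\label{bound}
\operatorname{vcd}(\Gamma)\leq dp.
\end{equation}
When the two sides agree we say that $\Gamma$ has \emph{maximal dimension}. Uniform lattices in $\Un(p,1)$ and $\Sp(p,1)$ are examples.

Our interest in these groups stems from compact Clifford--Klein forms. Kassel and Tholozan showed that a discrete subgroup of $\SU(2n,2)$ acts properly and cocompactly on $\SU(2n,2)/\Sp(n,1)$ exactly when it is $P_1$-Anosov of maximal dimension \cite{KT}. The shape of a compact quotient of a reductive homogeneous space $\mathcal X$ by a torsion-free group $\Gamma$ is predicted by Tholozan's \emph{geometric fibration conjecture} \cite[\S 8]{Tho}, \cite[\S 1]{KMT}. It says that $\Gamma$ is the fundamental group of a closed aspherical manifold $M$, and that there is a smooth $\Gamma$-equivariant fibre bundle $\mathcal X\to\widetilde M$ whose fibres are translates of the maximal compact subspace of $\mathcal X$.

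The cases of the conjecture recorded in \cite{KMT} are the standard quotients, the group manifolds $\SO(n,1)$ \cite{GK}, and the real counterpart of the space above:

\begin{thm}[\cite{BaM,MST,KT}]\label{old}
The geometric fibration conjecture holds for $\SO(2n,2)/\Un(n,1)$. The base $\widetilde M$ is a spacelike hypersurface in anti-de Sitter space.
\end{thm}

The real theory has been extended to all signatures \cite{SST,BK}, and it is flexible. Real hyperbolic manifolds and many Gromov--Thurston manifolds occur as $M$ in Theorem \ref{old}, see \cite{MST}. We show that over $\C$ and $\HH$ the dimension alone imposes much more.

\begin{thm}\label{main}
Let $p>q$ and let $\Gamma\subset G$ be $P_1$-Anosov of maximal dimension.
\begin{enumerate}
\item If $\F=\C$, then the set of negative lines in $\PP(V)$ contains a contractible complex submanifold $Z$ of dimension $p$, with positive definite tangent spaces, on which $\Gamma$ acts properly and cocompactly. If $\Gamma$ is torsion-free, then $\Gamma\backslash Z$ is a smooth projective variety.
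\item If $\F=\HH$, then $\Gamma$ is conjugate to a uniform lattice in $\Sp(p,1)\times\Sp(q-1)$.
\end{enumerate}
\end{thm}

\begin{thm}\label{fibration}
The geometric fibration conjecture holds for $\SU(2n,2)/\Sp(n,1)$ for all $n\geq 2$. The manifold $M$ can be taken to be a smooth complex projective variety of dimension $2n$.
\end{thm}

We assume neither that $\Gamma$ is abstractly a lattice or a K\"ahler group, nor that its limit set has any regularity. The latter may be compared with Zimmer's rigidity theorem for complex convex divisible sets \cite{Zim}, which asks for a $C^1$ boundary.

One step of the proof loosely resembles an argument of Hamlet and Okuda \cite{HO}. For $n\geq2$ the algebra $\mathfrak{su}(n,1)$ contains two copies of $\mathfrak{sl}(2,\R)$ whose neutral elements differ by a factor two. They correspond to a vertical and a horizontal circle in the boundary of the ball. Hamlet and Okuda use the first copy to fix the weighted Dynkin diagram of the second, and for a nonholomorphic tight homomorphism they find a label that is too large.

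We compare vertical and horizontal scales for a discrete group. The limit set of $\Gamma$ is swept out by graphs over spheres bounding balls of dimension $p-q+1\geq 2$. When we use $\Gamma$ to magnify the vertical direction of such a sphere by $r^{-2}$, its horizontal directions are magnified by $r^{-1}$. The values of the graph function get an extra factor, governed by the last label in the diagram of the magnifying element. Unless $\Gamma$ comes from a rank one group, this label is unbounded almost everywhere, and this forces the horizontal derivative to be $\F$-linear. Differentiating and rescaling at infinity goes back to Mostow and Pansu \cite{Mos,Pan}. Our volume estimate is in the spirit of \cite{PSW}, and the proof of (\ref{bound}) in that of \cite{CT}.

Theorem \ref{fibration} shows that no real hyperbolic manifold occurs as $M$, since its fundamental group is not K\"ahler \cite{CaT}. We do not treat $p=q$. Nor do we decide whether $Z$ can be nonlinear, so the existence of nonstandard quotients in Theorem \ref{fibration} is left open.

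\section{Preliminaries}

We start with conventions. Scalars act on the right, and Hermitian forms are conjugate-linear in the first variable. Singular values $\sigma_1\geq\sigma_2\geq\cdots$ are counted over $\F$. We write $A\lesssim B$ for an inequality up to a multiplicative constant, and $A\asymp B$ if also $B\lesssim A$. Throughout, $s=q-1$ and $m=p-q$.

\subsection{Coordinates on the space of null lines}\label{coordinates}

Let $W=\F^s\oplus\F^m\oplus\F^s$, with elements $h=(y,z,a)$. Let $V=\F\oplus W\oplus\F$, with elements $(v,h,w)$. The Hermitian forms are
\[
\la h,h'\ra=z^*z'+y^*a'+a^*y',\qquad
\la (v,h,w),(v',h',w')\ra=\la h,h'\ra-\bar vw'-\bar wv'.
\]
Norms $|\cdot|$ are the Euclidean norms in these coordinates. We denote the null lines $[1:0:0]$ and $[0:0:1]$ by $0$ and $\infty$.

The null lines not orthogonal to $\infty$ are the lines $[1:h:w]$ with $2\re w=\la h,h\ra$. They form a group $N$ under
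\[
(h,w)(h',w')=(h+h',\,w+w'+\la h,h'\ra).
\]
Left translation by $x\in N$ is induced by a unipotent element $n_x\in G$. The stabilizer of both $0$ and $\infty$ is the product of the isometry group $\Un(W)$, a compact group of unit scalars, and the dilations
\[
\delta_r(v,h,w)=(r^{-1}v,h,rw),\qquad r>0.
\]
On $N$ we have $\delta_r(h,w)=(rh,r^2w)$. For $x,x'\in N$ put
\[
\rho(x,x')=|\la(1,h,w),(1,h',w')\ra|^{1/2}.
\]
This function is invariant under $N$ and $\Un(W)$, and $\delta_r$ multiplies it by $r$.

A maximal isotropic subspace $U\subset W$ gives a subgroup $\{(u,0):u\in U\}$ of $N$. Each coset $xU$ spans a maximal isotropic subspace of $V$ that does not contain $\infty$, and consists of all lines in it that are not orthogonal to $\infty$. The quotient $N/U$ is diffeomorphic to $\R^{dp-1}$. We give it the quotient of a fixed Haar measure on $N$ by the Euclidean measure on $U$.

For $U_0=\{(0,0,a)\}$, coordinates on $N/U_0$ are $y$, $z$ and
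\[
\omega=w-y^*a=\tfrac12|z|^2+\beta,\qquad\beta\in\im\F.
\]
Thus $N/U_0=\F^s\times N_0$, where $N_0=\{(z,\omega):2\re\omega=|z|^2\}$ is the boundary of a Siegel domain. For $\zeta\in\F^m$ the element $\exp\zeta=((0,\zeta,0),\frac12|\zeta|^2)$ commutes with $U_0$. Right multiplication by $\exp(r\zeta)$ is therefore a measure preserving flow on $N/U_0$. It fixes $y$, and its generator is the horizontal vector field
\[
X_\zeta=\partial_\zeta+\im(z^*\zeta)\cdot\partial_\beta .
\]

\subsection{Anosov subgroups}

We use the following standard facts \cite{GW,GGKW,KLP}. A $P_1$-Anosov group $\Gamma$ is discrete and word hyperbolic. Its boundary is equivariantly homeomorphic to a set $\Lambda$ of null lines, the \emph{limit set}, and distinct lines of $\Lambda$ are never orthogonal. An element $\gamma$ of infinite order is proximal, with attracting and repelling eigenlines $\gamma^\pm\in\Lambda$.

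When $\Lambda$ is infinite, $\Gamma$ acts properly and cocompactly on triples of distinct points of $\Lambda$, and every finite index subgroup acts minimally on $\Lambda$. By \cite{BeM} we have $\operatorname{vcd}(\Gamma)=\dim\Lambda+1$. The link with Clifford--Klein forms is:

\begin{thm}[{\cite[Theorem 1.11 and Table 1]{KT}}]\label{KT}
A discrete subgroup of $\SU(2n,2)$ acts properly and cocompactly on $\SU(2n,2)/\Sp(n,1)$ if and only if it is $P_1$-Anosov and $\dim\Lambda=4n-1$.
\end{thm}

\begin{lma}\label{graph}
Every $P_1$-Anosov subgroup of $G$ satisfies $\dim\Lambda\leq dp-1$. If equality holds and $p>q$, then
\begin{enumerate}
\item every maximal isotropic subspace of $V$ contains exactly one line of $\Lambda$, and this line depends continuously on the subspace,
\item the span of $\Lambda$ is nondegenerate, of signature $(p,q')$ for some $q'\geq1$.
\end{enumerate}
\end{lma}

\begin{proof}
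We may assume that $\infty\in\Lambda$. Then $S=\Lambda\setminus\{\infty\}$ lies in $N$. An isotropic subspace contains at most one line of $\Lambda$, so $S\to N/U_0$ is injective. This gives the bound.

Suppose that equality holds. Some compact subset of $S$ then has dimension $dp-1$, so its image in $N/U_0$ has an interior point. Hence $\Lambda$ has an open subset homeomorphic to $\R^{dp-1}$. By minimality $\Lambda$ is a closed topological manifold.

The maximal isotropic subspaces of $V$ form the connected Stiefel manifold of $q$-frames in $\F^p$. Those containing a given null line form a submanifold of codimension $dp-1$. So the pairs consisting of a line of $\Lambda$ and a maximal isotropic subspace containing it form a closed manifold of the same dimension as the Stiefel manifold. The projection to the Stiefel manifold is injective, hence a homeomorphism by invariance of domain. This proves (1).

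Let $V'$ be the span of $\Lambda$, and let $j$ be the dimension of its radical. The quotient by the radical has signature $(p',q')$ with $p'\leq p-j$ and $q'\leq q<p$. The set $\Lambda$ embeds there as a set of pairwise nonorthogonal null lines, which is all that the proof of the bound used. Thus $\max(p',q')\geq p$, so $p'=p$ and $j=0$.
\end{proof}

To find the Zariski closure we need a classical result of Cartan.

\begin{thm}[\cite{GQS}]\label{cartan}
If a complex Lie algebra of matrices acts irreducibly and contains a matrix of rank one, then its derived algebra is the full special linear algebra or a full symplectic algebra.
\end{thm}

\begin{lma}\label{dense}
Suppose that $p>q$, that $\Gamma$ has maximal dimension and that $\Lambda$ spans $V$. Then the Zariski closure of $\Gamma$ contains $\SU(p,q)$ if $\F=\C$, and equals $\Sp(p,q)$ if $\F=\HH$.
\end{lma}

\begin{proof}
Let $L$ be the identity component of the Zariski closure, with Lie algebra $\mathfrak l$. We may assume that $\Gamma\subset L$. Pick $\gamma\in\Gamma$ of infinite order, and coordinates with $\gamma^+=0$ and $\gamma^-=\infty$. Let $Y$ be a closed $L$-orbit of null lines. If $Y$ were orthogonal to $\infty$, it would be orthogonal to all of $\Lambda$, which spans $V$. So $\gamma$ attracts some point of $Y$ to $0$. It follows that $0\in Y$ and $\Lambda\subset Y$.

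The kernel of the $\im\F$-valued form $\theta=dw-\la h,dh\ra$ on $N$ is the $G$-invariant horizontal distribution. Hence $\theta$ has constant rank on the tangent spaces of $Y\cap N$. Suppose that it is not onto. Near $0$ there is then a smooth family of nonzero real functionals $\lambda$ on $\im\F$ with $\lambda\theta=0$ on $Y$. Differentiating, we find that $T_0Y\cap W$ is isotropic for the real symplectic form $\lambda(\im\la\cdot,\cdot\ra)$. Therefore
\[
\dim Y\leq \tfrac d2(p+q-2)+d-2<dp-1,
\]
a contradiction.

So $\mathfrak l\to T_0Y\to\im\F$ is onto, and it is $\gamma$-equivariant. Let $\kappa>1$ be the spectral radius of $\gamma$. The eigenvalues of $\gamma$ on the target have modulus $\kappa^{-2}$. By proximality, the part of the Lie algebra of $G$ on which $\operatorname{Ad}\gamma$ has eigenvalues of this modulus is $\mathfrak z_\infty$, where for a null vector $x$ we put
\[
\mathfrak z_x=\{u\mapsto x\beta\la x,u\ra:\beta\in\im\F\}.
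\]
Counting dimensions gives $\mathfrak z_\infty\subset\mathfrak l$. By minimality $\mathfrak z_x\subset\mathfrak l$ for all $x\in\Lambda$.

View $V$ as a complex vector space. A nonzero $\mathfrak l$-invariant complex subspace fails to be orthogonal to some $x\in\Lambda$. It then contains $x$, hence every line of $\Lambda$, and so equals $V$. The complexification of $\mathfrak z_x$ contains a matrix of rank one, so Theorem \ref{cartan} applies. For $\F=\HH$ this finishes the proof. For $\F=\C$, the only real form of a symplectic algebra that contains a matrix of rank one is the split form. Its invariant Hermitian forms have $p=q$, which is excluded.
\end{proof}

\subsection{Rescaling the limit set}\label{rescaling}

In this subsection $\Gamma$ is as in Lemma \ref{dense}, $q\geq2$, and the coordinates are any ones with $\infty\in\Lambda$. Put $S=\Lambda\setminus\{\infty\}$. By Lemma \ref{graph}, the map $S\to N/U$ is a homeomorphism for every maximal isotropic $U\subset W$. We pull back the measure on $N/U$ to a measure $\mu_U$ on $S$, and write $\mu=\mu_{U_0}$. In particular $S$ is the graph of a continuous function
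\[
a\colon\F^s\times N_0\to\F^s .
\]

\begin{lma}\label{normalize}
There is a compact set $C\subset G$, with $c0,c\infty\in\Lambda$ for all $c\in C$, such that for every $x\in S$ and $r>0$ there exists $l\in\Un(W)$ with $n_x\delta_rl\in\Gamma C$.
\end{lma}

\begin{proof}
The set $S$ is connected and $\rho(x,x')\to\infty$ as $x'\to\infty$. So we can choose $x'\in S$ with $\rho(x,x')=r$. Choose $\gamma\in\Gamma$ with $\gamma^{-1}(x,\infty,x')$ in a fixed compact set of distinct triples. Then choose $c_0$ in a fixed compact subset of $G$ with $c_0(0,\infty)=\gamma^{-1}(x,\infty)$.

The element $n_x^{-1}\gamma c_0$ fixes $0$ and $\infty$, so it equals $\delta_{r'}lk$ with $k$ a unit scalar. The point $c_0^{-1}\gamma^{-1}x'$ stays in a compact set of lines orthogonal to neither $0$ nor $\infty$, and its $\rho$-distance to $0$ is $r/r'$. Hence $r\asymp r'$, and $n_x\delta_rl=\gamma c_0k^{-1}\delta_{r/r'}$ has the required form.
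\end{proof}

For each $(x,r)$ we fix such an $l=l(x,r)$ and put $g(x,r)=n_x\delta_rl$. The singular values of $l$ are $e^{\pm t_1},\dots,e^{\pm t_s}$ and $1$, where $t_1\geq\dots\geq t_s\geq0$. For an $s$-dimensional subspace $U\subset W$, let $J(U)$ be the real Jacobian of $l^{-1}|_U$. These quantities depend on $(x,r)$.

If $g(x,r)=\gamma c$, then $g(x,r)^{-1}S$ equals $S_c=c^{-1}\Lambda\setminus\{\infty\}$. The point of $S_c$ in a coset $x'U$ depends continuously on $(c,x',U)$, and it is $0$ when $x'=0$. Moreover $\rho(0,\cdot)$ tends to infinity at $\infty$. By compactness, the following statements hold uniformly in $c\in C$ and in the maximal isotropic subspace $U$:
\begin{enumerate}
\item[(U1)] for each $\kappa>0$ the set $\{x'\in S_c:\rho(0,x')\leq\kappa\}$ is bounded in $N$,
\item[(U2)] if $x'$ is close enough to $0$, the point of $S_c$ in $x'U$ has $\rho(0,\cdot)<\kappa$,
\item[(U3)] if $x'$ stays in a bounded set, so does the point of $S_c$ in $x'U$.
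\end{enumerate}
Let $B(x,r)=\{x'\in S:\rho(x,x')<r\}$.

\begin{lma}\label{volume}
The function $\rho$ is a quasi-metric on $S$. For each $\kappa>0$ we have
\[
\mu_U(B(x,\kappa r))\asymp r^{dp+d-2}J(U),
\]
uniformly in $x$, $r$ and the maximal isotropic subspace $U$. In particular $\mu$ is doubling.
\end{lma}

\begin{proof}
Put $g=g(x,r)$. If $x'$ and $x''$ are within $r$ of $x$, then $g^{-1}x'$ and $g^{-1}x''$ are bounded by (U1). Hence $\rho(x',x'')\lesssim r$.

The map $g$ multiplies the Haar measure of $N$ by $r^{d(p+q-2)+2(d-1)}$. It sends cosets of $l^{-1}U$ to cosets of $U$, and multiplies their measure by $r^{ds}/J(U)$. So the induced map $N/l^{-1}U\to N/U$ has constant Jacobian $r^{dp+d-2}J(U)$. By (U1) and (U2), the image of $g^{-1}B(x,\kappa r)$ in $N/l^{-1}U$ has measure bounded above and below.
\end{proof}

\subsection{Two results from analysis}

\begin{thm}[\cite{CW}]\label{doubling}
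Let $\mu$ be a doubling Radon measure on a locally compact quasi-metric space with open balls. Then almost every point of a Borel set is a density point of it. For every Radon measure $\nu$, the quantity $\sup_{r\leq1}\nu(B(x,r))/\mu(B(x,r))$ is finite for $\mu$-almost every $x$.
\end{thm}

\begin{thm}[{\cite[Chapter 18]{Rud}}]\label{extension}
Let $m\geq1$. A continuous function on the unit sphere of $\C^{m+1}$ that satisfies the tangential Cauchy--Riemann equations in the sense of distributions extends continuously to a holomorphic function on the ball.
\end{thm}

It suffices to check the equations away from one point. Indeed, cutting off at distance $\varepsilon$ from the point produces an error $O(\varepsilon^{2m})$.

\section{Proof of the Main Theorems}

The two fields are treated together until the last step. The common part is contained in two lemmas, both in the setting of Section \ref{rescaling}.

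\begin{lma}\label{lemma1}
For $\mu$-almost every $x\in S$ we have $\limsup_{r\to0}t_s(x,r)=\infty$.
\end{lma}

\begin{lma}\label{lemma2}
For every $y\in\F^s$ the function $a(y,\cdot)$ on $N_0$ satisfies
\begin{equation}\label{CR}
X_{\zeta\lambda}a=(X_\zeta a)\lambda,\qquad\zeta\in\F^m,\ \lambda\in\F,
\end{equation}
in the sense of distributions.
\end{lma}

Over the real numbers equation (\ref{CR}) would say nothing, in agreement with the flexibility in Theorem \ref{old}.

\begin{proof}[Proof of Lemma \ref{lemma1}]
For $K\geq1$ let $\Omega$ be the set of $x$ with $t_s(x,r)\leq K$ for all $r\leq1/K$. By Theorem \ref{doubling} it is enough to show that no point $x_0\in S$ is a density point of the closure of $\Omega$.

Write $g_n=g(x_0,1/n)=\gamma_nc_n$, and take Cartan decompositions $\gamma_n=k_na_nk_n'$. After passing to a subsequence, $c_n\to c$ and $k_n'$ converges. The element $a_n$ does not contract its first $q$ coordinates. So there is a maximal isotropic subspace $F^-$ with the following property. For each $q$-dimensional $F$ with $F\cap(F^-)^\perp=0$, there is $\varepsilon>0$ such that $|\gamma_nu|\geq\varepsilon|u|$ for all $u\in F$ and all large $n$.

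By Lemma \ref{dense} and \cite{BL}, the group $\Gamma$ contains an element $\gamma$ with $q$ eigenvalues of modulus greater than one. Let $F$ be the corresponding invariant subspace. The conditions $F\cap(F^-)^\perp=0$ and $\gamma^+\neq c\infty$ are Zariski open, so we can arrange them by conjugating $\gamma$ in $\Gamma$. Then
\begin{equation}\label{large}
\liminf_{n\to\infty}\sigma_q(\gamma_n\gamma^j)\longrightarrow\infty\qquad\text{as }j\to\infty.
\end{equation}

Choose disjoint compact neighbourhoods $O^\pm$ of $\gamma^\pm$ in $\Lambda$, and a point $\eta\in\Lambda$ outside both. For large $j$, the point $\gamma^{-j}c\infty$ is interior to $O^-$ and $\gamma^j(O^+\cup\{\eta\})$ avoids $c\infty$. Fix such a $j$, let $n$ be large, and let $x\in\gamma_n\gamma^jO^+$. Put $x'=\gamma_n\gamma^j\eta$ and $r=\rho(x,x')$. The points $g_n^{-1}x$ and $g_n^{-1}x'$ lie in $c_n^{-1}\gamma^j(O^+\cup\{\eta\})$, which is bounded in $N$. Hence $x\in B(x_0,C_j/n)$ and $r\leq C_j/n$ for a constant $C_j$.

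Since $\gamma_n^{-1}\infty=c_n\infty$, the element $(\gamma_n\gamma^j)^{-1}$ moves the triple $(x,\infty,x')$ into $O^+\times O^-\times\{\eta\}$. Write $g(x,r)=\gamma'c'$. Then $\gamma'^{-1}$ moves the same triple to $c'(0,\infty,x'')$ with $\rho(0,x'')=1$, which also lies in a fixed compact set of distinct triples. By properness, $\gamma'^{-1}\gamma_n\gamma^j$ lies in a finite set independent of $n$, $j$ and $x$. As $x$ is close to $x_0$ and $r\leq 1$, we get
\[
\sigma_q(\gamma_n\gamma^j)\lesssim\sigma_q(\delta_rl(x,r))\leq e^{t_s(x,r)}
\]
with a constant independent of $n$ and $j$.

By (\ref{large}) we can fix $j$ so that $\gamma_n\gamma^jO^+$ is disjoint from $\Omega$ for all large $n$. This set equals $g_n(c_n^{-1}\gamma^jO^+)$. It lies in $B(x_0,C_j/n)$, and contains a ball of radius $\varepsilon_j/n$ about $\gamma_n\gamma^+$ for some $\varepsilon_j>0$. Since $\mu$ is doubling, $x_0$ is not a density point.
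\end{proof}

\begin{proof}[Proof of Lemma \ref{lemma2}]
We first approximate the difference quotients of $a$ by $\F$-linear maps. We then bound these maps and the error, and let the scale tend to zero.

Fix $x\in S$ and $r>0$, and write $l=l(x,r)$ and $g=g(x,r)$. Define an $\F$-linear map $A\colon\F^m\to\F^s$ by requiring $l^{-1}(0,\zeta,A\zeta)$ to be perpendicular to $l^{-1}U_0$ for the Euclidean product. This vector is also orthogonal to $l^{-1}U_0$ for $\la\cdot,\cdot\ra$. On vectors orthogonal to a maximal isotropic subspace in both senses, the two forms agree. This is clear for $U_0$, and the common isometry group of the two forms is transitive on maximal isotropic subspaces. Hence
\[
|l^{-1}(0,\zeta,A\zeta)|=|\zeta|.
\]

Let $|\zeta|\leq1$ and let $x'$ be the point of $S$ in the coset $x\exp(r\zeta)U_0$. The image of this coset under $g^{-1}$ is the coset of $l^{-1}U_0$ through $(l^{-1}(0,\zeta,A\zeta),\frac12|\zeta|^2)$. That point is bounded, so $g^{-1}x'$ is bounded by (U3). The $W$-component of $g^{-1}x'$ is $l^{-1}(0,\zeta,\Delta_\zeta)$, where
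\[
\Delta_\zeta=\frac{a(x')-a(x)}{r}
\]
is the difference quotient of $a$ along $X_\zeta$. Subtracting, we obtain
\begin{equation}\label{approx}
|l^{-1}(0,0,\Delta_\zeta-A\zeta)|\lesssim1 .
\end{equation}

The largest value of $J$ on $s$-dimensional subspaces is $J_{\max}=e^{d(t_1+\dots+t_s)}$. Define $R=R(x,r)\geq1$ by $R^d=J_{\max}/J(U_0)$. The singular values of $l^{-1}|_{U_0}$ are at most $e^{t_1},\dots,e^{t_s}$, and their product is $e^{t_1+\dots+t_s}/R$. So the smallest one is at least $e^{t_s}/R$, and (\ref{approx}) gives
\begin{equation}\label{error}
|\Delta_\zeta-A\zeta|\lesssim Re^{-t_s}.
\end{equation}

To bound $A$, let $|\zeta|=1$. Replace the $i$th basis vector of $U_0$ by $(0,\zeta,0)$, and call the resulting subspace $U'$. The Euclidean projection to $l^{-1}U_0$ sends $l^{-1}(0,\zeta,0)$ to $-l^{-1}(0,0,A\zeta)$. Hence $J(U')\geq|(A\zeta)_i|^dJ(U_0)$, and so $|(A\zeta)_i|\leq R$. Together with (\ref{error}) this shows that $|\Delta_\zeta|\lesssim R$.

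The value $J_{\max}$ is attained on a maximal isotropic subspace, and $J\geq J_{\max}/2$ within a fixed angle of that subspace. So there are finitely many maximal isotropic subspaces $U_1,\dots,U_k$ with $\sum_iJ(U_i)\asymp J_{\max}$ for every $l$. Put $\nu=\sum_i\mu_{U_i}$. By Lemma \ref{volume},
\begin{equation}\label{ratio}
R(x,r)^d\asymp\frac{\nu(B(x,r))}{\mu(B(x,r))}.
\end{equation}
Doubling gives $\mu(B(x,r))\asymp\mu(B(x'',r))$ for $x''\in B(x,r)$. By Fubini's theorem, the $\mu$-integral of the right side of (\ref{ratio}) over a compact set is therefore bounded uniformly in $r\leq1$.

Thus the difference quotients along $X_\zeta$ are bounded in $L^d_{\mathrm{loc}}(N/U_0)$. Since $d>1$, the distribution $X_\zeta a$ lies in $L^d_{\mathrm{loc}}$. The continuous function $a$ is then locally absolutely continuous on almost every flow line, and $\Delta_\zeta\to X_\zeta a$ almost everywhere as $r\to0$.

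Now let $|\zeta|=|\lambda|=1$. As $A$ is $\F$-linear, (\ref{error}) gives
\[
|X_{\zeta\lambda}a-(X_\zeta a)\lambda|\lesssim\liminf_{r\to0}Re^{-t_s}
\]
almost everywhere. At almost every point, $R$ stays bounded by (\ref{ratio}) and Theorem \ref{doubling}, and $t_s$ is unbounded by Lemma \ref{lemma1}. So the right side vanishes, and (\ref{CR}) holds on $\F^s\times N_0$. The fields $X_\zeta$ do not involve $y$ and $a$ is continuous, so it holds for each fixed $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{graph} the span $V'$ of $\Lambda$ has signature $(p,q')$. Its orthogonal complement is definite, so $\Gamma$ acts on $V'$ with finite kernel as a $P_1$-Anosov group. If $q'=1$, then $\Lambda$ is the whole boundary of the ball in $\PP(V')$. So $\Gamma$ acts cocompactly on this ball, and both statements hold. Otherwise we replace $V$ by $V'$, which puts us in the setting of Section \ref{rescaling}.

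Let first $\F=\HH$. By Lemmas \ref{lemma2} and \ref{quaternionic} we have $a(y,z,\beta)=a(y,z,0)+b\beta$ for some $b=b(y)\in\HH^s$. As $\beta\to\infty$, the corresponding point of $S$ tends to the line $[0:(0,0,b):1+y^*b]$. This line lies in $\Lambda$ and is orthogonal to $\infty$, so $b=0$. Hence $\Lambda$ is invariant under the centre of $N$.

The Lie algebra of the stabilizer of $\Lambda$ is thus nonzero, and it is normalized by $\Gamma$. By Lemma \ref{dense} it is all of $\mathfrak{sp}(p,q)$. Then $\Lambda$ contains every null line, and for $q\geq2$ some of these are orthogonal to each other. This contradiction proves (2).

From now on $\F=\C$. We attach holomorphic balls to $\Lambda$ and show that they fit together.

\emph{Step 1: the balls.} Let $E\subset V$ be an isotropic subspace of dimension $s$ that contains no line of $\Lambda$. The space $E^\perp/E$ has signature $(m+1,1)$, and its null lines correspond to the maximal isotropic subspaces containing $E$. By Lemma \ref{graph}, the set $\Lambda_E=\Lambda\cap\PP(E^\perp)$ is a continuous graph over this sphere of null lines.

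We can choose coordinates with $\infty\in\Lambda_E$ and $E=U_0$. Then $\Lambda_E$ is the closure of the part $y=0$ of $S$. In the affine chart $v+\omega=1$ it is the graph of $a/(1+\omega)$. The functions $z$ and $\omega$ satisfy (\ref{CR}), so these are the tangential Cauchy--Riemann equations. By Lemma \ref{lemma2} and Theorem \ref{extension}, $\Lambda_E$ bounds a unique holomorphic graph $D_E\subset\PP(E^\perp)$ over the ball of negative lines in $E^\perp/E$.

Let $Z$ be the union of all $D_E$. It is $\Gamma$-invariant and consists of negative lines.

\emph{Step 2: compatibility.} Let $\xi\in D_E$, and let $E'$ be any isotropic subspace of dimension $s$ orthogonal to $\xi$. We claim that $E'$ contains no line of $\Lambda$ and that $\xi\in D_{E'}$.

Both $E$ and $E'$ are maximal isotropic in $\xi^\perp$. For $u\in E'\setminus E$, the subspace $(E\cap u^\perp)+\C u$ is again maximal isotropic, meets $E$ in a hyperplane, and has larger intersection with $E'$. So we may assume that $E\cap E'$ is a hyperplane in $E$.

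Let $Y$ be an irreducible component through $\xi$ of $D_E\cap\PP(E'^\perp)$. It has dimension at least $m\geq1$, and its boundary lies in $\Lambda\cap\PP(E'^\perp)$. By the maximum principle in the ball $D_E$, this boundary has at least two points. If $E'$ contained a line of $\Lambda$, no other line of $\Lambda$ could be orthogonal to $E'$. So $E'$ contains none.

The equations of the graph $D_{E'}$ are holomorphic on $Y$, continuous on its closure, and zero on its boundary. They therefore vanish on $Y$, which proves the claim. In particular
\begin{equation}\label{slice}
Z\cap\PP(E^\perp)=D_E,
\end{equation}
and no point of $Z$ is orthogonal to a line of $\Lambda$.

\emph{Step 3: the topology of $Z$.} Take any coordinates with $\infty\in\Lambda$. By Step 2, $Z$ lies in the chart $v=1$. For $y\in\C^s$, the isotropic subspace
\[
E_y=\{(0,(0,0,u),y^*u):u\in\C^s\}
\]
contains no line of $\Lambda$. The points of the chart orthogonal to it are those with the given value of $y$. By (\ref{slice}), $Z$ is the set
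\begin{equation}\label{equation}
a=a(y,z,\omega),\qquad\omega=w-y^*a,\qquad2\re\omega>|z|^2,
\end{equation}
where $a(y,\cdot)$ now denotes the holomorphic extension to the Siegel domain. By Lemma \ref{graph} the boundary values of $a/(1+\omega)$ on the sphere depend continuously on $y$, hence so does the extension. Thus $(y,z,\omega)$ is a homeomorphism from $Z$ onto the product of $\C^s$ and the Siegel domain. In particular $Z$ is contractible.

\emph{Step 4: the complex structure.} Let $\xi_0\in Z$, and let $E$ be any maximal isotropic subspace of $\xi_0^\perp$. By Step 2 we can choose coordinates with $\infty\in\Lambda_E$ and $E=U_0$. Then $y=0$ at $\xi_0$. For small $y$ the contraction principle solves (\ref{equation}) for $a$. So near $\xi_0$ the set $Z$ is a graph $a=f(y,\tau)$, where $\tau=(z,w)$, and $f$ is continuous and holomorphic in $\tau$. By Cauchy's formula $\partial_\tau f$ is continuous too.

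We show that $f$ is complex differentiable in $y_j$ at each point $\xi$ of this graph. Let $(y,\tau)$ be the coordinates of $\xi$, and let $E_1\subset E_y$ be the hyperplane $u_j=0$. The space $(\xi+E_1)^\perp/E_1$ has signature $(m+2,1)$, so it is spanned by null vectors. The tangent space $T_\xi D_{E_y}$ injects into it. We can therefore choose a null vector $u'$ orthogonal to $\xi+E_1$ but not to $T_\xi D_{E_y}$. Put $E'=E_1+\C u'$.

By (\ref{slice}), $D_{E'}$ is cut out of $Z$ by fixing $y_i$ for $i\neq j$ and imposing $\la u',\cdot\ra=0$. The last equation has nonzero derivative in some coordinate $\tau_k$. By the implicit function theorem with a continuous parameter, it determines $\tau_k$ near $\xi$. So $y_j$ and the other $m$ coordinates of $\tau$ give an injective holomorphic map from a neighbourhood of $\xi$ in $D_{E'}$ to $\C^{m+1}$. As $\dim D_{E'}=m+1$, this map is biholomorphic onto an open set.

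Hence $Z$ contains a holomorphic curve $\varepsilon\mapsto(y+\varepsilon e_j,\tau(\varepsilon),a(\varepsilon))$ through $\xi$. The continuity of $\partial_\tau f$ gives
\[
f(y+\varepsilon e_j,\tau)=a(\varepsilon)-\partial_\tau f(y,\tau)\tau'(0)\varepsilon+o(\varepsilon),
\]
which is the desired differentiability. Being continuous and separately holomorphic, $f$ is holomorphic. So $Z$ is a complex submanifold of dimension $s+m+1=p$.

The graph description also shows that $T_{\xi_0}Z\subset\xi_0^\perp$ meets $E$ trivially. Since $E$ was arbitrary, $T_{\xi_0}Z$ contains no nonzero null vector. It is therefore definite, and it is positive because $p>q-1$.

\emph{Step 5: the action.} The map $\xi\mapsto(T_\xi Z)^\perp\subset V$ is an equivariant map from $Z$ to the symmetric space of negative $q$-planes. So $\Gamma$ acts properly. The quotient of $Z$ by a torsion-free subgroup of finite index is an aspherical manifold of real dimension $2p$. Its fundamental group has cohomological dimension $2p$, so the manifold is closed.

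Finally, give the tautological line bundle the metric $-\la\cdot,\cdot\ra$. Its curvature $-i\partial\bar\partial\log(-\la\xi,\xi\ra)$ is the form induced on the tangent spaces, and it is positive on $Z$. By Kodaira's theorem the quotient is projective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fibration}]
Let $V=\C^{2n,2}$. The group $\Sp(n,1)$ is the centralizer in $\SU(V)$ of an antilinear map $I_0$ with $I_0^2=-1$ and $\la I_0u,I_0u'\ra=\la u',u\ra$. We identify $\mathcal X=\SU(2n,2)/\Sp(n,1)$ with the conjugacy class of $I_0$. Each $I\in\mathcal X$ defines a complex symplectic form $\sigma_I(u,u')=\la Iu,u'\ra$.

For a negative $2$-plane $\Pi$ put $\mathcal X_\Pi=\{I:I\Pi=\Pi\}$. Since $\Sp(n,1)$ is transitive on negative quaternionic lines, $\mathcal X_\Pi$ is a single orbit of the stabilizer of $\Pi$. So the sets $\mathcal X_\Pi$ are the translates of the maximal compact subspace. Each has codimension $4n$ and is a deformation retract of $\mathcal X$.

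Let $\Gamma$ be a torsion-free discrete group acting properly and cocompactly on $\mathcal X$. Since $2n>2$, Theorems \ref{KT} and \ref{main} provide a manifold $Z$ with $M=\Gamma\backslash Z$ projective and aspherical. For $\xi\in Z$ we have an orthogonal decomposition $V=\xi\oplus T_\xi\oplus N_\xi$, with $T_\xi$ the tangent space and $N_\xi$ a negative line. Put $\Pi(\xi)=\xi\oplus N_\xi$ and
\[
\mathcal E=\{(\xi,I)\in Z\times\mathcal X:I\in\mathcal X_{\Pi(\xi)}\}.
\]
This is a smooth bundle over $Z$, of the same dimension as $\mathcal X$. It remains to prove that the projection $e\colon\mathcal E\to\mathcal X$ is a diffeomorphism.

The map $e$ is equivariant, and it is a homotopy equivalence because $Z$ is contractible. The group $\Gamma$ acts freely, properly and cocompactly on both sides. So $e$ is proper and descends to a homotopy equivalence of closed oriented manifolds. Hence it has degree $\pm1$.

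Restricting $\sigma_I$ to $\xi\otimes((\xi\oplus T_\xi)/\xi)$ defines a holomorphic section $\eta_I$ of a holomorphic vector bundle of rank $2n$ on $Z$. The line $I\xi$ is always orthogonal to $\xi$. So $\eta_I(\xi)=0$ if and only if $I\xi=N_\xi$, that is, if and only if $(\xi,I)\in\mathcal E$.

As a section over $Z\times\mathcal X$, $\eta$ vanishes transversally. To see this, let $u$ span $\xi$ and let $u'\in T_\xi$. There is an element of $\mathfrak{su}(V)$ that sends $u$ to $u'$, kills $N_\xi$ and maps $T_\xi$ into $\xi$. It changes $\sigma_I(u,\cdot)|_{T_\xi}$ at the rate $-\sigma_I(u',\cdot)|_{T_\xi}$, and $\sigma_I$ is nondegenerate on $T_\xi$ when $(\xi,I)\in\mathcal E$.

It follows that $(\xi,I)$ is a regular point of $e$ exactly when $\xi$ is a nondegenerate zero of $\eta_I$. The derivative of $\eta_I$ is complex linear, so all regular points count with the same sign. Thus every regular value of $e$ has exactly one preimage.

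Now let $I$ be arbitrary. The zero set of $\eta_I$ is nonempty and compact, since $e$ is proper of nonzero degree. It is analytic, and the K\"ahler form of the contractible manifold $Z$ is exact, so it is finite. By properness and conservation of number, the sum of the multiplicities of its points equals the number of zeros of $\eta_{I'}$ for a nearby regular value $I'$. That number is one. So $\eta_I$ has a single zero, which is nondegenerate. Hence $e$ is a diffeomorphism, and $\mathcal X\cong\mathcal E\to Z$ is the required fibration.
\end{proof}

\section{Appendix}

This appendix contains the computation used for $\F=\HH$. We parametrize $N_0$ by $(z,\beta)$.

\begin{lma}\label{quaternionic}
Let $m\geq1$ and let $a\colon N_0\to\HH^s$ be a continuous solution of (\ref{CR}). Then $a(z,\beta)=a(z,0)+b\beta$ for a constant $b\in\HH^s$.
\end{lma}

\begin{proof}
All derivatives are taken in the sense of distributions. Let $e_0=1,e_1,e_2,e_3$ be the standard basis of $\HH$, and let $T_i$ be the derivative in $\beta$ in the direction $e_i$. Fix a unit vector $\zeta$ and put $X_i=X_{\zeta e_i}$. For each cyclic permutation $(i,j,k)$ of $(1,2,3)$ we have
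\[
[X_0,X_i]=2T_i=-[X_j,X_k].
\]
Put $f=X_0a$, so that $X_ia=fe_i$. Put also $b=X_0f$ and $b_i=(X_if)e_i$. Applying the two brackets to $a$ gives
\[
2T_ia=(b+b_i)e_i,\qquad 2T_ia=(b_j+b_k)e_i.
\]
The three relations $b+b_i=b_j+b_k$ imply $b_1=b_2=b_3=b$. Hence $T_ia=be_i$.

The fields $T_i$ commute with all horizontal fields, so each $be_i$ again satisfies (\ref{CR}). For any $\zeta'\in\HH^m$ this gives
\[
(X_{\zeta'e_1}b)e_i=(X_{\zeta'}b)e_ie_1 .
\]
For $i=1$ we get $X_{\zeta'e_1}b=(X_{\zeta'}b)e_1$, and for $i=2$ we get $X_{\zeta'e_1}b=-(X_{\zeta'}b)e_1$. So all horizontal derivatives of $b$ vanish. The horizontal fields generate the Lie algebra of $N_0$, and therefore $b$ is constant.
\end{proof}

\end{document}
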